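\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Steady flow past a body with weak suction]
{On the vanishing viscosity limit for steady flows past a three-dimensional body with weak suction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct steady solutions of the incompressible Navier-Stokes equations past a three-dimensional body through whose surface fluid is withdrawn at a small uniform speed $\e$. The viscosity $\nu$ is restricted only by $\nu^\beta\le\e$ for some $\beta<1/3$, so the suction may vanish with the viscosity. In that case the solutions converge to d'Alembert's potential flow and the force on the body tends to zero. No symmetry is assumed. We require that the stagnation points of the potential flow be nondegenerate and lie on the body, and that the fluid leave the wall at only one of them, as it does for every ellipsoid. The flux through the boundary is arbitrarily large compared with the viscosity, which places the problem outside the known existence theory. The proof combines the outflow correctors of Mazzucato, Wang, and Wei (arXiv:2510.01101) with a coercive estimate for the three-dimensional suction layer and a weighted vorticity estimate that rules out a Burgers vortex behind the body.
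\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the steady motion of a slightly viscous incompressible fluid past a bounded three-dimensional body whose surface absorbs a small amount of fluid.

The \emph{Euler equations} (EE) have a classical steady solution outside such a body, namely the potential flow of d'Alembert, which exerts no force on it. This flow is not expected to be a limit of steady solutions of the \emph{Navier-Stokes equations} (NSE) with the no-slip condition. The pressure rises along the rear of the body, the boundary layer separates, and a wake of finite width forms. In the paper that introduced boundary layers, Prandtl \cite{Prandtl} also showed by experiment that separation can be prevented by suction at the wall. Suction has since become a standard means of flow control; see \cite{SG}, and \cite{PT} for experiments with a porous cylinder. The corresponding mathematical question is whether a weak suction gives rise, at high Reynolds number, to steady solutions of the NSE close to the potential flow. As far as we know, this has been open for every bounded body in $\R^3$, including the ball.

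The question contains two problems. The first is existence. Leray \cite{Leray} constructed steady flows past a three-dimensional body, at every viscosity, when the net flux through the boundary is zero. His result extends to fluxes that are small compared with the viscosity \cite{Finn,Galdi}, and Korobkov, Pileckas, and Russo \cite{KPR} allowed any flux under axial symmetry. There are also perturbative results for boundary values close to those of a harmonic gradient, which go back to Fujita and Morimoto \cite{FM}. For large fluxes and general data, existence is a well-known open problem. The second problem is the \emph{vanishing viscosity limit}. Steady Prandtl expansions at impermeable walls have been justified in a number of settings, among them \cite{GN,GM,GI,GZ,IM}. These works concern planar layers along a flat wall and do not apply to a flow that closes up behind a body.

Permeable walls are better understood in the unsteady case. Temam and Wang \cite{TW} proved the vanishing viscosity limit in a channel with injection and suction, Gie, Hamouda, and Temam \cite{GHT} treated curved walls, and Mazzucato, Wang, and Wei \cite{MWW} allowed general oblique data. The mechanism is that outflow at speed $\e$ confines the layer to the width $\nu/\e$ and reduces the Prandtl equation to a linear ordinary differential equation in the normal variable. As explained in \cite{MWW}, exponentially decaying divergence-free correctors can then be built to any order. The interaction of the layer with the remainder is absorbed by Hardy's inequality, which requires the tangential mismatch to be small compared with the suction. Bounds on the dissipation for larger mismatch are given in \cite{YMMV}. The closest steady result is the recent work of Mazzucato, Wang, Wang, Wang, and Wei \cite{MWWWW}, who justify the expansion in the half-plane for a fixed suction that dominates both the tangential velocity and the mismatch. Their Euler flow moves towards the wall everywhere. We also mention the work of Li and Wang \cite{LW} on the steady Prandtl equation with suction.

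Here we use the outflow correctors to solve both problems for an open class of bodies, which contains all ellipsoids in any orientation (see Theorem \ref{t:main}). The suction may be any sufficiently small constant, or it may tend to zero like $\nu^\beta$ with $\beta<1/3$. The mismatch is of order one, so it exceeds the suction by an unbounded factor.

Two new estimates are needed. Inside the layer, the Hardy argument is no longer available. We reduce the linearized equations on the curved wall to a system of Orr-Sommerfeld and Squire type \cite{Squire}, and test the first equation with the quotient of the unknown by the velocity profile. This multiplier is due to McLeod for Poiseuille flow; see \cite[Chapter 10]{HM} and its extension by Galdi, Gazzola, Korobkov, Ren, and Sperone \cite{GGKRS}. Related quotients are central to \cite{GN,GI,GZ}. For the suction profile it turns out to give an exact positive identity, whatever the mismatch. Outside the layer, the suction creates a stagnation point in the fluid just behind the body, where vorticity is stretched. The local linearized problem at this point has a kernel, the Burgers vortex \cite{Burgers,GW}, so no local argument can give an estimate. We exclude the kernel by using the fact that the flux of vorticity through a surface enclosing the body is zero.

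The argument is laid out as follows. Section \ref{s:prelim} states the theorem and collects the geometric and analytic tools. Section \ref{s:corr} constructs the correctors. Sections \ref{s:layer} and \ref{s:outer} contain the linear estimates inside and outside the layer. Section \ref{s:rem} solves the equation for the remainder and completes the proof.

We write $\|\cdot\|_p$ for the $L^p$ norm and $\jx=(1+|x|^2)^{1/2}$. Constants $c,C>0$ and exponents $k$ are independent of $\nu$ and $\e$ and may vary between formulas. The notation $a\lesssim b$ means $a\le C\nu^{-K}b$ \emph{with an exponent $K$ that depends only on the body}. We fix a smooth nonincreasing function $\theta$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

\section{Statement of the Problem and Preliminaries}\label{s:prelim}

Subsection \ref{ss:setting} describes the boundary value problem and our result. Subsection \ref{ss:coord} introduces coordinates and operators attached to the wall, and Subsection \ref{ss:oseen} recalls the linear theory used at infinity.

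\subsection{Steady flow past a body with suction}\label{ss:setting}

Let $\Omega\subset\R^3$ be the exterior of a smooth closed surface $\Gamma$ diffeomorphic to a sphere. Let $n$ be the unit normal pointing into $\Omega$, and let $d(x)$ be the distance to $\Gamma$. We consider
\begin{equation}\label{NSE}
\begin{cases}
u\cdot\nabla u-\nu\Delta u+\nabla p=0 &\text{in }\Omega,\\
\dv u=0&\text{in }\Omega,\\
u=-\e n&\text{on }\Gamma,\\
u\to e_1&\text{as }|x|\to\infty.
\end{cases}
\end{equation}
The force on the body, including the momentum of the absorbed fluid, is
\[
\mathbf F=\int_\Gamma\big(\mathbb Tn-(u\cdot n)u\big),\qquad \mathbb T=-pI+\nu(\nabla u+\nabla u^T).
\]

For $\e\ge0$, the potential solution of the EE with the same normal velocity is $\nabla\Phi_\e$, where
\[
\Delta\Phi_\e=0\ \text{ in }\Omega,\qquad \partial_n\Phi_\e=-\e\ \text{ on }\Gamma,\qquad \Phi_\e-x_1\to0\ \text{ at infinity}.
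\]
We denote its tangential trace by $A=\nabla_\Gamma\Phi_\e$. D'Alembert's flow is $\nabla\Phi_0$, and its zeros in $\overline\Omega$ are the \emph{stagnation points}. At a stagnation point on $\Gamma$, tangential differentiation of $\partial_n\Phi_0=0$ shows that $n$ is an eigenvector of $\nabla^2\Phi_0$. We speak of an \emph{attachment point} if the corresponding eigenvalue is negative. Our assumption on the body is
\begin{equation}\label{H}\tag{H}
\begin{gathered}
\nabla^2\Phi_0\text{ is invertible at every stagnation point,}\\
\text{and all stagnation points but one are attachment points.}
\end{gathered}
\end{equation}
At a maximum of $\Phi_0|_\Gamma$ the two tangential eigenvalues are negative, so the normal one is positive. The exceptional point in \eqref{H} is therefore the unique maximum point of $\Phi_0|_\Gamma$. We call it the \emph{rear point}.

We can now state our result.

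\begin{Theorem}\label{t:main}
Assume \eqref{H}, and let $0<\beta<1/3$ and $M\ge1$. There are $\e_0,C>0$ such that, whenever
\begin{equation}\label{range}
0<\nu^\beta\le\e\le\e_0,
\end{equation}
problem \eqref{NSE} has a solution $(u,p)\in C^\infty(\overline\Omega)$ with $u-e_1\in L^4(\Omega)$ and $\nabla u\in L^2(\Omega)$, which satisfies
\begin{equation}\label{main1}
\begin{cases}
|u-\nabla\Phi_\e|\le C\big(\nu/\e+e^{-\e d/(2\nu)}\big)&\text{in }\Omega,\\
|u-\nabla\Phi_\e+Ae^{-\e d/\nu}|\le C\nu/\e^2&\text{in a fixed collar of }\Gamma,\\
|(\nu/\e)\,\partial_nu-A|\le C\nu/\e^2&\text{on }\Gamma,
\end{cases}
\end{equation}
where $A$ is extended as a constant along normals, and
\begin{equation}\label{main2}
\begin{cases}
\|\curl u\|_{H^1(\{d>(\nu/\e)\log^2\nu\})}\le C\nu^M,\\
\big|\mathbf F-\e|\Gamma|e_1\big|\le C\nu^M.
\end{cases}
\end{equation}
In particular, if $\e\to0$ subject to \eqref{range}, then $\mathbf F\to0$ and $u\to\nabla\Phi_0$, uniformly away from $\Gamma$ and in $L^r_{\rm loc}(\overline\Omega)$ for every $r<\infty$.
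\end{Theorem}

\begin{Remark}
Suppose that $\Phi_0|_\Gamma$ has only two critical points, both nondegenerate, and that $a\cdot\nabla\Phi_0\ge0$ on $\Gamma$ for some constant vector with $a\cdot e_1>0$. Then $a\cdot\nabla\Phi_0>0$ in $\Omega$ by the maximum principle, and \eqref{H} holds. This gives two families of examples.

For an ellipsoid in any orientation, $\Phi_0$ coincides on $\Gamma$ with an affine function $a\cdot x+a_0$ \cite[\S114]{Lamb}. Thus $a\cdot\nabla\Phi_0=|a|^2-(a\cdot n)^2$ on $\Gamma$. By Green's formula, $a\cdot e_1-1$ is the quotient of $\|\nabla\Phi_0-e_1\|_2^2$ by the volume of the body, so it is positive.

For a smooth body of revolution $\{r\le h(x_1)\}$, $r=|(x_2,x_3)|$, we have $\nabla\Phi_0=(2f+rf_r)e_1-rf_{x_1}e_r$. Here $f$ is harmonic outside the body in $\R^5$ with the same meridian, vanishes on its boundary, and tends to $1/2$. By Hopf's lemma $\nabla f$ is a positive multiple of $n$ on $\Gamma$. Hence $|\nabla\Phi_0|$ is comparable to $r$ on $\Gamma$, and $a=e_1$ works.

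Since nondegenerate zeros persist and remain isolated, \eqref{H} is stable under small smooth deformations of $\Gamma$.
\end{Remark}

From now on we assume \eqref{range}, and we decrease $\e_0$ whenever necessary. We set
\[
\delta=\frac\nu\e,\qquad \mu=\frac{\nu}{\e^2},\qquad L=\log^2\nu,\qquad Y=\frac d\delta.
\]
Then $\nu\le\delta\le\mu\le\mu/\e\le\nu^{1-3\beta}$. Consequently, for all $k,c>0$,
\begin{equation}\label{small}
L^k\mu/\e\to0\quad\text{and}\quad \nu^{-k}e^{-cL}\to0\qquad\text{as }\e\to0.
\end{equation}

\subsection{Operators in boundary normal coordinates}\label{ss:coord}

In a collar of $\Gamma$ we write $x=s+yn(s)$ with $s\in\Gamma$ and $0\le y\le y_0$, and we split vector fields as $v=v'+v_3n$ with $v'\in T_s\Gamma$. Let $J=\det(I+y\nabla_\Gamma n)$ and $G=J(I+y\nabla_\Gamma n)^{-1}$. Then $J=1+O(y)$, $G=I+O(y)$, and
\begin{equation}\label{divgrad}
\nabla\phi=J^{-1}G\nabla_\Gamma\phi+\phi_yn,\qquad J\dv v=\dv_\Gamma(Gv')+\partial_y(Jv_3).
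\end{equation}

Let $\Lambda_0=(-\Delta_\Gamma)^{1/2}$. On functions of mean zero define the Riesz transforms $\mathcal R=\nabla_\Gamma\Lambda_0^{-1}$ and $\mathcal R_\perp=n\times\mathcal R$. Since $\Gamma$ carries no harmonic one-forms, $(f,g)\mapsto\mathcal Rf+\mathcal R_\perp g$ is unitary onto the square integrable tangent fields, and it intertwines $\Lambda_0^2$ with the Hodge Laplacian. We use the calculus of classical pseudodifferential operators on $\Gamma$ \cite[Chapter 7]{Taylor}. Let $a$ be a smooth tangent field and $\nabla_a$ the covariant derivative. By cancellation of principal symbols, $[\Lambda_0,\nabla_a]$ has order one, and
\begin{equation}\label{comm}
\mathcal R^*\nabla_a-\nabla_a\mathcal R^*,\qquad \mathcal R_\perp^*\nabla_a-\nabla_a\mathcal R_\perp^*,\qquad f\mapsto\mathcal R^*(a\Lambda_0f)+\nabla_af
\end{equation}
have order zero. Their norms are controlled by finitely many derivatives of $a$.

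If $\phi$ is harmonic in $\{d>y\}$ and vanishes at infinity, then $\phi_y=-\mathcal N_y\phi$ on $\{d=y\}$, where $\mathcal N_y$ is the Dirichlet-to-Neumann operator. It is an isomorphism $H^{j+1}(\Gamma)\to H^j(\Gamma)$ for every integer $j$, and $\mathcal N_0-\Lambda_0$ has order zero \cite[Chapter 7, \S11]{Taylor}. Pulling back to a fixed domain shows that $\mathcal N_y$ depends smoothly on $y$ in these operator norms.

\subsection{The Oseen operator}\label{ss:oseen}

Let $\Y=L^{4/3}(\Omega)\cap L^2(\Omega)$, and let $\X$ be the space of divergence-free fields that vanish on $\Gamma$ and have finite norm
\[
\|w\|_\X=\|w\|_4+\|\nabla w\|_2+\|\partial_1w\|_{4/3}+\|\nabla^2w\|_{4/3}+\|\nabla^2w\|_2.
\]
Elements of $\X$ belong to $W^{1,6}$, so they are bounded and tend to zero at infinity. By H\"older's inequality,
\begin{equation}\label{bilinear}
\|v\cdot\nabla w\|_\Y\le C\|v\|_\X\|w\|_\X.
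\end{equation}

For each $f\in\Y$ the Oseen system $\partial_1w-\nu\Delta w+\nabla p=f$ has exactly one solution with $w\in\X$ and $\nabla p\in\Y$, and the same holds in $\R^3$. For the first four terms of the norm, this is the case $q=4/3$ of \cite[Theorems VII.7.1 and VII.4.1]{Galdi}. The last term is then controlled by summing the local $H^2$ estimates for the Stokes system \cite[Chapter IV]{Galdi}. In $\R^3$ the viscosity can be scaled out, which gives
\begin{equation}\label{oseen}
\|w\|_{\X(\R^3)}\lesssim\|f\|_{\Y(\R^3)}.
\end{equation}

\section{The Prandtl-Type Equation and the Correctors}\label{s:corr}

We fix $m\ge1$ and construct an approximate solution with error $O(\nu^m)$. Constants $C$ may depend on $m$, but the exponents hidden in $\lesssim$ will not. The construction follows \cite{MWW}, with $\mu$ as the expansion parameter and with potential flows as interior terms.

Consider families of smooth functions or vector fields of $(s,Y)$, indexed by $(\nu,\e)$. A family is of class $\mathcal S$ if each derivative $\nabla_\Gamma^i\partial_Y^j$ is $O(e^{-\gamma Y})$ on $\Gamma\times[0,\infty)$ for every $\gamma<1$. It is of class $\mathcal P$ if each such derivative is bounded by a polynomial in $Y$ on $\Gamma\times[0,4L]$. In both cases the bounds must be uniform in $(\nu,\e)$. If $g(s,y)$ has uniformly bounded derivatives, then $g(s,\delta Y)-g(s,0)\in\delta\mathcal P$. With $\theta_L=\theta(Y/L)$, we have $(1-\theta_L)\mathcal S\subset\nu^k\mathcal S$ for every $k$, by \eqref{small}.

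Let $V\in\mathcal S$ be a tangential field supported in $Y\le L$. Put
\[
Z=J^{-1}\int_Y^\infty\dv_\Gamma(GV)\,dY',\qquad \varphi=V+\delta Zn.
\]
By \eqref{divgrad}, the corrector $\varphi$ is divergence free, and it is supported in $Y\le L$. Let $h[V]$ be the harmonic function in $\Omega$ that vanishes at infinity and satisfies $\partial_nh[V]=-Z(\cdot,0)$. We set
\[
\Phi=\Phi_\e+\delta h[V],\qquad u[V]=\nabla\Phi+\varphi.
\]
On $\Gamma$, the normal component of $u[V]$ is $-\e$, and its tangential component is
\begin{equation}\label{slip}
A+\delta\nabla_\Gamma h[V]+V(\cdot,0).
\end{equation}

Since $u[V]\cdot n\in-\e+\delta\mathcal P$ and $\e/\delta=\nu/\delta^2=1/\mu$, the field $u=u[V]$ satisfies
\begin{align*}
u\cdot\nabla u-\nu\Delta u-\tfrac12\nabla|\nabla\Phi|^2
&=u\cdot\nabla\varphi+\varphi\cdot\nabla\nabla\Phi-\nu\Delta\varphi\\
&=-\mu^{-1}(V_{YY}+V_Y)+\mathcal M_0(V),
\end{align*}
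where $\mathcal M_0(V)\in\mathcal S$ is supported in $Y\le L$. We remove its normal component with a pressure corrector. If $\pi=\int_Y^\infty\mathcal M_0(V)\cdot n\,dY'$, then $\mathcal M(V)=\mathcal M_0(V)+\delta\nabla\pi$ is tangential. With the pressure $-\frac12|\nabla\Phi|^2+\delta\pi$, the error in the NSE is therefore
\begin{equation}\label{resid}
-\mu^{-1}(V_{YY}+V_Y)+\mathcal M(V).
\end{equation}
The map $\mathcal M$ is the sum of a linear and a quadratic expression, built from operations that preserve $\mathcal S$. Hence, if $V,\tilde V\in\mathcal S$ and $V-\tilde V\in\mu^j\mathcal S$, then $\mathcal M(V)-\mathcal M(\tilde V)\in\mu^j\mathcal S$.

For $g\in\mathcal S$ and uniformly smooth $a$, the Prandtl-type problem $V_{YY}+V_Y=g$, $V(\cdot,0)=a$, has the solution
\[
T(g,a)=ae^{-Y}-\int_0^Ye^{Y'-Y}\int_{Y'}^\infty g\,dY''\,dY'\in\mathcal S.
\]
We define
\[
V_0=-\theta_LAe^{-Y},\qquad V_{j+1}=\theta_L\,T\big(\mu\mathcal M(V_j),\,-A-\delta\nabla_\Gamma h[V_j]\big).
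\]
As $\delta\le\mu$, induction gives $V_{j+1}-V_j\in\mu^{j+1}\mathcal S$. For $V=V_j$, $j\ge1$, the error \eqref{resid} equals $\mathcal M(V_j)-\mathcal M(V_{j-1})$ up to cutoff terms, so it lies in $\mu^j\mathcal S$. The slip \eqref{slip} equals $a_j=\delta\nabla_\Gamma h[V_j-V_{j-1}]$, which is $O(\delta\mu^j)$ with all its derivatives.

Choose $j$ with $(1-3\beta)j\ge m$. Choose also $\eta\in C_c^\infty([0,1))$ with $\eta(0)=1$ and $\int\eta=0$, and let $V=V_j-\eta(Y)G^{-1}a_j$. This change does not affect $Z(\cdot,0)$ or $h$. It thus makes \eqref{slip} vanish, while \eqref{resid} stays in $\mu^j\mathcal S$. The field $u^a=u[V]$ satisfies
\begin{equation}\label{approx}
\begin{cases}
u^a\cdot\nabla u^a-\nu\Delta u^a+\nabla p^a=f^a,\qquad |f^a|\le C\nu^m,\\
\dv u^a=0,\\
u^a=-\e n\quad\text{on }\Gamma,\\
u^a=\nabla\Phi,\quad f^a=0\quad\text{for }Y\ge L.
\end{cases}
\end{equation}
Moreover,
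\begin{equation}\label{size}
|\nabla^i(\Phi-\Phi_\e)|\le C\delta\jx^{-1-i},\qquad u^a-\nabla\Phi\in-Ae^{-Y}+\mu\mathcal S.
\end{equation}
In particular, if $U$ denotes the tangential part of $u^a$, then
\begin{equation}\label{profile}
U\in qA+\mu\mathcal P,\qquad u^a_3\in-\e+\delta\mathcal P,\qquad q(Y)=1-e^{-Y}.
\end{equation}

The next two sections concern the linearized operator
\[
\mathcal Lw=u^a\cdot\nabla w+w\cdot\nabla u^a-\nu\Delta w.
\]

\section{Sobolev Estimates in the Boundary Layer}\label{s:layer}

Let $v\in\X$ satisfy $\mathcal Lv+\nabla p=F$, and assume that $\curl v=0$ for $Y>3L$. In this section we prove that
\begin{equation}\label{layer}
\|v\|_\X\lesssim\|F\|_2.
\end{equation}

We use the rescaled operators
\[
D=\delta\nabla_\Gamma,\quad D_a=\delta\nabla_a,\quad \Lambda=\delta\Lambda_0,\quad \partial=(D,\partial_Y),\quad \Delta_\delta=\partial_Y^2-\Lambda^2.
\]
Let $\Sigma=\Gamma\times(0,4L)$ and $\Sigma'=\Gamma\times(3L,4L)$, with the measure $ds\,dY$. We denote by $|\cdot|_j$ and $|\cdot|_j'$ the $H^j$ norms on $\Sigma$ and $\Sigma'$ formed with the derivatives $\partial$, and by $|\cdot|_{-1}$ the dual norm of $H^1_0(\Sigma)$. Operators of order zero on $\Gamma$ are bounded for $|\cdot|_j$, $j\ge0$, uniformly in $\delta$. By \eqref{profile} and \eqref{small}, all derivatives of $U$ in $(s,Y)$ are bounded on $\Sigma$.

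\subsection{Reduction to two scalar equations}

Define
\[
\psi=\int_0^Y\mathcal R^*(Gv')\,dY',\qquad \chi=\mathcal R_\perp^*(Gv'),\qquad E=|\psi|_2+|\chi|_1.
\]
Both functions have mean zero on $\Gamma$. From \eqref{divgrad} and the boundary condition,
\begin{equation}\label{poltor}
Gv'=\mathcal R\psi_Y+\mathcal R_\perp\chi,\qquad Jv_3=\Lambda\psi,\qquad \psi=\psi_Y=\chi=0\ \text{ at }Y=0.
\end{equation}
It follows that $|v|_1\le CE$ and $|\psi|_3\le CL|v|_2$.

We first express the irrotationality of $v$ in terms of $\psi$ and $\chi$. The set $\{Y>3L\}$ is simply connected, so $v=\delta\nabla\phi$ there, with $\phi$ harmonic and vanishing at infinity. On $\Sigma'$, \eqref{poltor} and \eqref{divgrad} give
\begin{equation}\label{phi}
\phi=-\mathcal N_y^{-1}J^{-1}\Lambda_0\psi,\qquad Gv'=\delta J^{-1}G^2\nabla_\Gamma\phi.
\end{equation}
Set $r=\psi_Y+\Lambda\psi$. Then $r=\delta B_1(y)\psi$ and $\chi=\delta B_2(y)\psi$ on $\Sigma'$, where $B_i(y):H^{j+1}(\Gamma)\to H^j(\Gamma)$ depends smoothly on $y$. At $y=0$ we have $B_2(0)=0$, and $B_1(0)=\Lambda_0\mathcal N_0^{-1}(\mathcal N_0-\Lambda_0)$ has order zero. Since $y\le4\delta L$,
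\begin{equation}\label{top0}
|r|_j'+|\chi|_j'\le C\delta L|\psi|_{j+1},\qquad j=1,2.
\end{equation}

By Green's formula and \eqref{phi}, for $3L<Y_1<4L$,
\[
\int_{Y>Y_1}|v|^2dx=-\delta\int_\Gamma(\phi\,\Lambda\psi)(\cdot,Y_1)\le C\delta\|\psi(\cdot,Y_1)\|_{L^2(\Gamma)}\|\Lambda\psi(\cdot,Y_1)\|_{L^2(\Gamma)}.
\]
Averaging over $Y_1\in(4L-2,4L-1)$ yields
\begin{equation}\label{tail}
\int_{Y>4L-1}|v|^2dx\le C\delta E^2.
\end{equation}

Now multiply the equation for $v$ by $\mu$ and put $\tilde p=p/\e$:
\begin{equation}\label{scaled}
-\delta^2\Delta v+\delta\nabla\tilde p=\mu F-\e^{-1}\delta\,(u^a\cdot\nabla v+v\cdot\nabla u^a).
\end{equation}
For $Y<4L-\frac12$ we apply the local Stokes estimates on balls of radius comparable to $\delta$. In the rest of $\Sigma$ we use \eqref{tail} and the fact that $v$ is harmonic. This bounds $|v|_2$, and then \eqref{scaled} bounds the pressure gradient:
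\begin{equation}\label{H2}
|v|_2+|\partial\tilde p|_0\le C\big(|F|_0+E/\e\big).
\end{equation}
Let $\mathcal F=|F|_0+\mu E$. From \eqref{H2} and \eqref{top0} we obtain
\begin{equation}\label{top}
\delta|v|_2+\delta|\partial\tilde p|_0+|r|_2'+\e^{-1}|r|_1'+|\chi|_1'\le CL^2\mathcal F.
\end{equation}

Below, $g_0,\dots,g_4$ denote terms with $|g_i|_0\le CL^k\mathcal F$. Let
\[
\mathcal H=-\Delta_\delta-\partial_Y+\e^{-1}D_U,
\]
where $\Lambda^2$ acts on tangent fields as $\delta^2$ times the Hodge Laplacian. We write \eqref{scaled} in the coordinates $(s,Y)$ for the unknowns $(Gv',Jv_3)$ and use \eqref{profile}. In the viscous and pressure terms, the curvature and the factors $G$ and $J$ produce errors with coefficients $O(\delta L)$. In the transport terms all errors involve at most one derivative of $v$ and have coefficients $O(\mu L^k)$. By \eqref{top},
\begin{equation}\label{system}
\begin{cases}
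\mathcal H(Gv')+\e^{-1}U_Y\Lambda\psi+D\tilde p=g_0,\\
\mathcal H\Lambda\psi+\tilde p_Y=g_1.
\end{cases}
\end{equation}
Apply $\mathcal R^*$ and $\mathcal R_\perp^*$ to the first equation. Each of the operators \eqref{comm} appears with the factor $\delta/\e=\mu$, so
\begin{align}
\mathcal H\psi_Y-\e^{-1}D_{U_Y}\psi+\Lambda\tilde p&=g_2,\label{pol}\\
\mathcal H\chi+\e^{-1}\mathcal R_\perp^*(U_Y\Lambda\psi)&=g_3.\label{squire}
\end{align}
To eliminate the pressure, differentiate \eqref{pol} in $Y$ and subtract $\Lambda$ applied to the second equation of \eqref{system}. The result is
\[
\mathcal H\Delta_\delta\psi-\e^{-1}D_{U_{YY}}\psi=\partial_Yg_2-\Lambda g_1+g_4,\qquad g_4=\e^{-1}[\Lambda,D_U]\Lambda\psi,
\]
and indeed $|g_4|_0\le C\mu|\psi|_2$. Finally we replace $U$ by $qA$ on the left, which produces an error involving $\psi$ only. For the Orr-Sommerfeld operator
\[
\mathcal O\psi=\Delta_\delta^2\psi+\Delta_\delta\psi_Y-\e^{-1}D_A(q\Delta_\delta\psi-q''\psi)
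\]
we conclude that
\begin{equation}\label{OS}
|\mathcal O\psi|_{-1}\le CL^k\Big(\mathcal F+\frac\mu\e|\psi|_2\Big).
\end{equation}

\subsection{The quotient estimate}

We modify $\psi$ so that it is defined for all $Y>0$. Let $\theta_1=\theta(Y-3L-1)$, and let $\hat\psi$ solve
\[
(\partial_Y+\Lambda)\hat\psi=\theta_1r,\qquad \hat\psi(\cdot,0)=0.
\]
Then $\hat\psi\in H^3(\Gamma\times\R_+)$ and $\hat\psi=\psi$ for $Y\le3L+1$. The function
\begin{equation}\label{hatlap}
\Delta_\delta\hat\psi=(\partial_Y-\Lambda)(\theta_1r)
\end{equation}
vanishes for $Y\ge3L+2$. Any $z$ that vanishes at $Y=0$ satisfies $|\partial z|_0\le|z_Y+\Lambda z|_0$. Applying this to $z=\psi-\hat\psi$, to $z_Y$, and to $\Lambda z$, we find
\begin{equation}\label{hatdiff}
|\psi-\hat\psi|_2\le CL|r|_1'.
\end{equation}

Let $\sigma=\hat\psi/q$. By \eqref{poltor} and Hardy's inequality, $\sigma\in H^2$ and $\sigma(\cdot,0)=0$. We compute $\langle\mathcal O\hat\psi,\sigma\rangle$ on $\Gamma\times\R_+$. The integrations by parts are justified by density.

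On an eigenspace $\Lambda=\xi$, the first two terms of $\mathcal O$ become $\partial_Y^4+\partial_Y^3-\xi^2(2\partial_Y^2+\partial_Y)+\xi^4$. Since $q''=-q'$, we have $\hat\psi''=q\sigma''+q'(2\sigma'-\sigma)$ and
\[
\int_0^\infty q'(2\sigma'-\sigma)(\sigma''-\sigma')=\int_0^\infty(2\sigma'-\sigma)(q'\sigma')'=-\sigma'(0)^2.
\]
Therefore
\begin{align*}
\int_0^\infty(\hat\psi''''+\hat\psi''')\sigma&=2\sigma'(0)^2+\int_0^\infty\hat\psi''(\sigma''-\sigma')
=\sigma'(0)^2+\int_0^\infty\big(q\sigma''^2+\tfrac12q'\sigma'^2\big),\\
-\int_0^\infty(2\hat\psi''+\hat\psi')\sigma&=\int_0^\infty(q\sigma'+q'\sigma)(2\sigma'-\sigma)
=\int_0^\infty\big(2q\sigma'^2+\tfrac12q'\sigma^2\big).
\end{align*}
Summing over the eigenspaces gives
\begin{equation}\label{Q}
\langle\Delta_\delta^2\hat\psi+\Delta_\delta\hat\psi_Y,\sigma\rangle\ge\mathcal Q:=\iint q\big(\sigma_{YY}^2+2|\Lambda\sigma_Y|^2+|\Lambda^2\sigma|^2\big)+\frac12\iint e^{-Y}|\partial\sigma|^2.
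\end{equation}

The quantity $\mathcal Q$ controls $\partial\sigma$ in $L^2(Y<2)$ and $\partial\sigma_Y$ in $L^2(Y>1)$. Integration in $Y$ gives
\begin{equation}\label{slices}
\|\partial\sigma(\cdot,Y)\|_{L^2(\Gamma)}^2\le CY\mathcal Q\quad(Y\ge1),\qquad \|\sigma(\cdot,Y)\|_{L^2(\Gamma)}^2\le C(1+Y)^3\mathcal Q.
\end{equation}
Hence
\begin{equation}\label{Qcontrol}
|\sigma|_1^2+|\hat\psi|_2^2\le CL^4\mathcal Q.
\end{equation}

For the transport term, let
\[
P=q\Delta_\delta\hat\psi-q''\hat\psi=\partial\cdot(q^2\partial\sigma).
\]
The function $\Delta_\delta\hat\psi$ is supported in $\overline\Sigma$, and $q''$ decays exponentially. Thus \eqref{slices} and \eqref{Qcontrol} imply
\[
\iint q^2|\partial\sigma|^2\le\iint|\sigma P|\le CL^4\mathcal Q.
\]
Integrating by parts, we find
\[
-\langle D_AP,\sigma\rangle=\delta\iint(\dv_\Gamma A)\Big(\sigma P+\frac12q^2|\partial\sigma|^2\Big)-\delta\iint q^2\,\nabla_{D\sigma}A\cdot D\sigma.
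\]
Only derivatives of $A$ appear on the right, and each comes with the factor $\delta$. So $\e^{-1}|\langle D_AP,\sigma\rangle|\le C\mu L^4\mathcal Q$, and \eqref{Q} gives
\begin{equation}\label{coercive}
\langle\mathcal O\hat\psi,\sigma\rangle\ge\tfrac12\mathcal Q.
\end{equation}

To bound the left side from above, write $\sigma=\theta_0\sigma+(1-\theta_0)\sigma$ with $\theta_0=\theta(Y-3L)$. On the support of $\theta_0$ we have $\hat\psi=\psi$, and \eqref{OS} applies. For the other part, \eqref{hatlap} and \eqref{slices} give
\[
|\langle\mathcal O\hat\psi,(1-\theta_0)\sigma\rangle|\le C\big(|r|_2'+\e^{-1}|r|_1'\big)|\sigma|_1+C\e^{-1}e^{-L}\mathcal Q,
\]
where the last term comes from $q''\hat\psi$ and is absorbed in \eqref{coercive}. Using \eqref{top}, \eqref{hatdiff}, and \eqref{Qcontrol}, we arrive at $|\psi|_2\le CL^k(\mathcal F+\mu\e^{-1}|\psi|_2)$. By \eqref{small},
\begin{equation}\label{psibound}
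|\psi|_2\le CL^k\mathcal F.
\end{equation}

\subsection{The Squire equation}

The function $\hat\chi=\theta_1\chi$ belongs to $H^1_0(\Sigma)$, so $|\hat\chi|_0\le4L|\partial\hat\chi|_0$ and
\[
\langle\mathcal H\hat\chi,\hat\chi\rangle=|\partial\hat\chi|_0^2-\frac\mu2\iint(\dv_\Gamma U)\hat\chi^2\ge cL^{-2}|\hat\chi|_1^2.
\]
By \eqref{squire}, $|\mathcal H\hat\chi|_0\le C(|g_3|_0+\e^{-1}|\psi|_1+|\chi|_1')$. Together with \eqref{top} and \eqref{psibound}, this yields
\begin{equation}\label{loop}
E\le CL^k\e^{-1}\mathcal F=CL^k\Big(\frac1\e|F|_0+\frac\mu\e E\Big).
\end{equation}
We use \eqref{small} once more to conclude that $E\lesssim\|F\|_2$. Then \eqref{H2} bounds $v$ in $H^2(\{Y<4L\})$. For $Y\ge4L$, \eqref{tail} and the standard estimates for the decaying harmonic function $\phi$ give $|\nabla^iv|\lesssim\jx^{-2-i}E$ for $i\le2$. This proves \eqref{layer}.

\section{Vorticity Estimates Outside the Layer}\label{s:outer}

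Now let $w\in\X$ be any solution of $\mathcal Lw+\nabla p=f\in\Y$, and set
\[
\omega=\curl w,\qquad \mathcal B=\|f\|_\Y+e^{-L/16}\|w\|_\X.
\]
In this section we prove that
\begin{equation}\label{outer}
\|\nabla\omega\|_{L^2(\{Y>2L\})}+\|\jx^{-1}\omega\|_{L^2(\{Y>2L\})}\lesssim\mathcal B.
\end{equation}
For $Y>L$ the approximate solution equals $b:=\nabla\Phi$ and has no vorticity. Hence $\omega\in H^1(\Omega)$ satisfies the closed equation
\begin{equation}\label{vort}
b\cdot\nabla\omega-\omega\cdot\nabla b-\nu\Delta\omega=\curl f,\qquad Y>L.
\end{equation}

\subsection{A weighted energy estimate}

Let $z_0^*$ be the rear point and $z_1^*,\dots,z_N^*$ the attachment points. By \eqref{size}, $|\nabla^i(\Phi-\Phi_0)|\le C\e\jx^{-1-i}$. We extend $\Phi$ and $\Phi_0$ across $\Gamma$ by a fixed linear extension operator. By \eqref{H}, $b$ has exactly one zero $z_j$ near each $z_j^*$, $z_j\to z_j^*$ as $\e\to0$, and
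\begin{equation}\label{blower}
|b(x)|\ge c\min\big(1,\min_j|x-z_j|\big),\qquad |\nabla b(x)|\le C\jx^{-3}\qquad\text{in }\Omega.
\end{equation}
For small $\e_0$, these constants depend only on $\Omega$.

Let $y_j$ be the signed distance from $\Gamma$ to $z_j$. Since $b\cdot n=-\e+O(\delta)$ on $\Gamma$, Taylor's formula along the normal gives
\[
0=-\e+O(\delta)+y_j\big(\partial_n^2\Phi_0(z_j^*)+o(1)\big).
\]
Thus $z_1,\dots,z_N$ lie inside the body and $z_0$ lies in the fluid, all at distance at least $c\e$ from $\Gamma$. Both $\delta L$ and $\sqrt\nu$ are $o(\e)$.

We use a weight that decreases along the flow, in the manner of Agmon estimates. For an integer $\ell\ge2$ to be chosen, let $M_0=4\ell(N+1)$ and
\[
\tau_j=\arsinh\frac{\arctan(\Phi-\Phi(z_j))}{M_0\nu},\qquad
\rho=\exp\Big(\frac{\min(Y-2L,0)}8-\ell\sum_{j=0}^N\big(\tau_j-\tau_j(z_0)\big)\Big).
\]
Then $\nabla\log\rho=-\alpha b+(8\delta)^{-1}\mathbf 1_{Y<2L}\,n$, where
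\[
\alpha=\sum_{j=0}^N\frac{\ell}{\big(1+(\Phi-\Phi(z_j))^2\big)\big(M_0^2\nu^2+\arctan^2(\Phi-\Phi(z_j))\big)^{1/2}}\le\frac1{4\nu}.
\]
For $Y<2L$ we have $b\cdot n=-\e+O(\delta L)\le-\e/2$. It follows that
\begin{equation}\label{kappa}
\kappa:=-b\cdot\nabla\log\rho\ge\alpha|b|^2+\frac{\mathbf 1_{Y<2L}}{16\mu}\ge2\nu|\nabla\log\rho|^2.
\end{equation}

Let $B_0$ be the ball with center $z_0$ and radius $\sqrt{M_0\nu}$. In $\Omega\setminus B_0$ we have $|x-z_j|^2\ge M_0\nu$ for every $j$. Near $z_j$, $|\Phi-\Phi(z_j)|\le C|x-z_j|^2$, and everywhere $|\Phi|\le C\jx$. With \eqref{blower}, these facts give $\alpha|b|^2\ge c\ell\jx^{-2}$ in $\Omega\setminus B_0$, where $c$ depends only on $\Omega$. We can therefore fix $\ell=\ell(\Omega)$ so that
\begin{equation}\label{stretch}
\kappa\ge8|\nabla b|+\jx^{-2}\qquad\text{in }\Omega\setminus B_0.
\end{equation}

With this choice, $\rho\lesssim1$ in $\Omega$, $\rho^{-1}\lesssim1$ for $Y\ge2L$, and $\rho\lesssim e^{-L/8}$ for $Y\le L+1$. Since $z_0^*$ is the only maximum point of $\Phi_0|_\Gamma$, the differences $\Phi(z_0)-\Phi(z_j)$, $j\ge1$, stay away from zero. Hence, locally uniformly in $X\in\R^3$ as $\e\to0$,
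\begin{equation}\label{rholimit}
\rho(z_0+\sqrt\nu X)\to\rho_\infty(X)=\exp\Big(-\ell\arsinh\frac{X\cdot SX}{2M_0}\Big),\qquad S=\nabla^2\Phi_0(z_0^*).
\end{equation}
In particular, $\rho\le C$ on $B_0$.

Let $\zeta=1-\theta(Y-L)$ and $\varpi=\zeta\omega$. Then $\varpi$ satisfies \eqref{vort} in all of $\Omega$, with right side $\zeta\curl f+\mathcal K$. The commutator $\mathcal K$ is supported in $L\le Y\le L+1$, and $\|\mathcal K\|_2\lesssim\|w\|_\X$. We test with $\rho\varpi\in H^1_0(\Omega)$. The transport term contributes $\frac12\int\kappa\rho|\varpi|^2$. By \eqref{kappa}, the viscous term contributes at least $\int\rho(\frac\nu2|\nabla\varpi|^2-\frac\kappa4|\varpi|^2)$. Thus
\[
\int\rho\Big(\frac\nu2|\nabla\varpi|^2+\Big(\frac\kappa4-|\nabla b|\Big)|\varpi|^2\Big)\le\int f\cdot\curl(\zeta\rho\varpi)+\int\rho\,\mathcal K\cdot\varpi.
\]
Define
\[
\mathcal D^2=\int\rho\Big(\nu|\nabla\varpi|^2+\big(\kappa+\jx^{-2}\big)|\varpi|^2\Big).
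\]
By \eqref{kappa} and the upper bounds on $\rho$, the right side of the energy inequality is $\lesssim\mathcal B\mathcal D$. Using \eqref{stretch}, we obtain
\begin{equation}\label{almost}
\mathcal D\le C\|\omega\|_{L^2(B_0)}+C\nu^{-K_1}\mathcal B,\qquad K_1=K_1(\Omega)\ge0.
\end{equation}

\subsection{The stagnation point behind the body}

We claim that $\mathcal D\le\nu^{-K_1-1}\mathcal B$ if $\e_0$ is small enough. This implies \eqref{outer}.

Suppose that the claim fails. Then there is a sequence of parameters with $\nu^\beta\le\e\to0$, and of corresponding solutions, for which $\mathcal B<\nu^{K_1+1}\mathcal D$. We normalize so that $\mathcal D=\nu^{3/4}$ and put $W_\nu(X)=\omega(z_0+\sqrt\nu X)$. The sets $\{Y>2L\}$ exhaust $\R^3$ in the variable $X$. By \eqref{rholimit}, $W_\nu$ is bounded in $H^1_{\rm loc}$. By \eqref{almost}, its $L^2$ norm on $\{|X|^2<M_0\}$ is bounded below. In the new variable, the right side of \eqref{vort} is the curl of a field with $L^2$ norm $\nu^{-5/4}\|f\|_2\le\nu^{1/2}$. A subsequence therefore converges in $L^2_{\rm loc}$ to a field $W\ne0$ with
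\begin{equation}\label{model}
SX\cdot\nabla W-SW-\Delta W=0,\qquad \int_{\R^3}\rho_\infty|W|^2<\infty.
\end{equation}

We now identify $W$. Choose axes in which the third basis vector is $n(z_0^*)$ and
\[
S=\operatorname{diag}(s_1,s_2,s_3)=\operatorname{diag}(-a_1,-a_2,\lambda),\qquad a_1,a_2>0,\quad\lambda=a_1+a_2.
\]
Write $X=(X',X_3)$. Distinguishing the cases $|X'|\ge C|X_3|$ and $|X'|\le C|X_3|$, we see that $\rho_\infty\ge c\langle X'\rangle^{2\ell}\langle X_3\rangle^{-4\ell}$. We may thus expand each component $W_i$ in the Hermite polynomials of $X_3$ for the weight $e^{-\lambda X_3^2/2}$. These are the eigenfunctions of $\lambda X_3\partial_3-\partial_3^2$, with eigenvalues $j\lambda$, $j\ge0$. Since $\ell\ge2$, the $j$th coefficient $g$ of $W_i$ belongs to $L^1(\R^2)$. It solves
\[
-(a_1X_1\partial_1+a_2X_2\partial_2)g-\Delta g+(j\lambda-s_i)g=0.
\]
After a Fourier transform, the continuous function $\tilde g(\xi)=e^{\xi_1^2/(2a_1)+\xi_2^2/(2a_2)}\hat g(\xi)$ satisfies $(a_1\xi_1\partial_1+a_2\xi_2\partial_2+\gamma)\tilde g=0$, where $\gamma=(j+1)\lambda-s_i\ge0$. That is,
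\[
\tilde g(\xi)=e^{\gamma t}\tilde g(e^{a_1t}\xi_1,e^{a_2t}\xi_2),\qquad t\in\R.
\]
Letting $t\to-\infty$, we find that $\tilde g$ vanishes if $\gamma>0$ and is constant if $\gamma=0$. The second case occurs only for $i=3$ and $j=0$. So $W$ is a Burgers vortex:
\begin{equation}\label{burgers}
W=c_*\,e^{-(a_1X_1^2+a_2X_2^2)/2}\,n(z_0^*),\qquad c_*\ne0.
\end{equation}

It remains to show that this vortex can carry no flux. For a small $c_0>0$, let
\[
\Theta(x)=\theta\Big(\frac{d(x)-d(z_0)}{c_0|x-z_0|}\Big).
\]
This function equals $1$ for $d\le d(z_0)$, vanishes outside a fixed ball, and satisfies $|\nabla\Theta|\le C|x-z_0|^{-1}$. Thus $\nabla\Theta$ is a curl-free field in $L^2$ with compact support in $\{Y>2L\}$, and
\begin{equation}\label{flux}
\int\omega\cdot\nabla\Theta=\int\curl w\cdot\nabla\Theta=0.
\end{equation}

On the support of $\nabla\Theta$ we have $0\le d(x)-d(z_0)\le c_0|x-z_0|$. If $c_0$ is small, this implies
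\begin{equation}\label{gap}
\Phi(x)-\Phi(z_0)\le-c|x-z_0|^2.
\end{equation}
Indeed, in a fixed small ball around $z_0$ the vector $x-z_0$ is almost orthogonal to $n(z_0^*)$, and \eqref{gap} follows from Taylor's formula. Outside that ball we have $d(x)\le Cc_0+o(1)$, and after decreasing $c_0$ we use that $\Phi_0<\Phi_0(z_0^*)$ on $\Gamma\setminus\{z_0^*\}$.

Every $\tau_j$ is an increasing function of $\Phi$. Hence \eqref{gap} gives $\rho\ge e^{-\ell\tau_0}\ge c|X|^{2\ell}$ on the support of $\nabla\Theta$. With $\Theta_\nu(X)=\Theta(z_0+\sqrt\nu X)$, the normalization of $\mathcal D$ yields, uniformly along the sequence,
\[
\int_{|X|>R}|W_\nu||\nabla\Theta_\nu|\,dX\le C\Big(\int_{|X|>R}|X|^{-2-2\ell}dX\Big)^{1/2}\le CR^{-1},\qquad R\ge1.
\]
By dominated convergence, $\nabla\Theta_\nu\to\nabla\Theta_\infty$ in $L^2_{\rm loc}$, where $\Theta_\infty=\theta(X_3/(c_0|X|))$. This function passes from $1$ to $0$ along every line parallel to the $X_3$ axis. Taking the limit in \eqref{flux}, we get
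\[
0=\int W\cdot\nabla\Theta_\infty\,dX=-\frac{2\pi c_*}{\sqrt{a_1a_2}}.
\]
This contradicts \eqref{burgers}, and \eqref{outer} is proved.

\section{The Remainder Equation}\label{s:rem}

We first combine \eqref{layer} and \eqref{outer} to invert the linearized operator, and then solve the nonlinear problem.

\subsection{Inversion of the linearized operator}

We keep the notation of Section \ref{s:outer}. Our aim is to subtract from $w$ a field that carries all of its vorticity outside the layer. With $\Pi=p+b\cdot w$, we have
\begin{equation}\label{rot}
\omega\times b+\nu\curl\omega+\nabla\Pi=f,\qquad Y>L.
\end{equation}
The shells $\mathcal C=\{2\delta L<d<y_0\}$ are simply connected and converge smoothly as $\e\to0$. We normalize $\Pi$ to have mean zero on $\mathcal C$. Let $w^\sharp$ be the divergence-free field in $\mathcal C$ that is tangent to $\partial\mathcal C$ and differs from $w$ by a gradient. The div-curl estimate $\|w^\sharp\|_{H^2(\mathcal C)}\le C\|\omega\|_{H^1(\mathcal C)}$ (see \cite{ABDG}), Poincar\'e's inequality, \eqref{rot}, and \eqref{outer} give
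\[
\|w^\sharp\|_{H^2(\mathcal C)}+\|\Pi\|_{H^1(\mathcal C)}\lesssim\mathcal B.
\]

Let $\vartheta=1-\theta(Y-2L)$. Extending by zero, we define on $\R^3$
\[
\tilde\omega=\vartheta\omega+\nabla\vartheta\times w^\sharp,\qquad \tilde f=\tilde\omega\times e_1+\nu\curl\tilde\omega+\nabla(\vartheta\Pi).
\]
Then $\dv\tilde\omega=0$ and $\curl\tilde f=(\partial_1-\nu\Delta)\tilde\omega$. For $Y>2L+1$ we have $\tilde f=f-\omega\times(b-e_1)$. Since $|b-e_1|\le C\jx^{-2}$ and $\jx^{-1}\in L^4$, it follows from \eqref{outer} that $\|\tilde f\|_{\Y(\R^3)}\lesssim\mathcal B$.

Let $\tilde w$ solve the Oseen system in $\R^3$ with force $\tilde f$. By \eqref{oseen}, $\|\tilde w\|_{\X(\R^3)}\lesssim\mathcal B$. The field $\curl\tilde w-\tilde\omega$ lies in $L^2$ and is annihilated by $\partial_1-\nu\Delta$, so it vanishes by Plancherel's theorem. In a fixed ball containing the collar, write $\tilde w=\curl\Psi$ with $\|\Psi\|_{H^3}\lesssim\mathcal B$, and set
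\[
v=w-\tilde w+\curl\big(\theta(Y)\Psi\big).
\]
Then $v\in\X$, $\curl v=0$ for $Y>3L$, and $\|w-v\|_\X\lesssim\mathcal B$. Moreover, $\mathcal Lv+\nabla p=f-\mathcal L(w-v)$, and the $L^2$ norm of the right side is $\lesssim\mathcal B$. Estimate \eqref{layer} now gives $\|w\|_\X\lesssim\mathcal B$. By \eqref{small}, the term $e^{-L/16}\|w\|_\X$ in $\mathcal B$ can be absorbed, and we obtain
\begin{equation}\label{linear}
\|w\|_\X\le C\nu^{-K}\|f\|_\Y,
\end{equation}
with $K$ independent of $m$.

The operator $\mathcal L$ differs from the Oseen operator by $w\mapsto(u^a-e_1)\cdot\nabla w+w\cdot\nabla u^a$. This map is compact from $\X$ to $\Y$, by Rellich's theorem and the decay $u^a-e_1=O(|x|^{-2})$, $\nabla u^a=O(|x|^{-3})$. By Subsection \ref{ss:oseen}, the map $(w,\nabla p)\mapsto\mathcal Lw+\nabla p$ is therefore Fredholm of index zero. It is injective by \eqref{linear}, hence invertible. We write $w=\mathcal Tf$ for the solution.

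\subsection{The nonlinear problem and the error estimates}

By \eqref{approx}, $u=u^a+w$ solves \eqref{NSE} if $w\in\X$ and
\[
w=-\mathcal T(f^a+w\cdot\nabla w).
\]
We have $\|f^a\|_\Y\le C\nu^m$. If $m>2K$, then \eqref{bilinear} and \eqref{linear} show that the right side is a contraction on a ball of radius $C\nu^{m-K}$ in $\X$. The resulting solution is smooth up to $\Gamma$ by elliptic regularity. Since $w\in W^{1,6}$, the local $W^{2,6}$ estimate for the Stokes system also gives $\|\nabla w\|_{L^\infty(\Gamma)}\lesssim\nu^m$. We fix $m$ so large that
\begin{equation}\label{wsmall}
\|w\|_\X+\|w\|_\infty+\|\nabla w\|_{L^\infty(\Gamma)}\le C\nu^M.
\end{equation}
The estimates \eqref{main1} follow from \eqref{size}, \eqref{profile}, and \eqref{wsmall}. The first estimate in \eqref{main2} holds because $\curl u=\curl w$ for $Y>L$.

Finally, we compute the force. The tensor $\mathbb P=u\otimes u-\mathbb T$ is divergence free, so $\mathbf F=\int\mathbb P\,\nabla\big(\theta(d/y_0)\big)$. On the shell $\{y_0/2<d<y_0\}$, the field
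\[
\nabla\big(p+\tfrac12|u|^2\big)=-\curl w\times u+\nu\Delta w
\]
is $O(\nu^M)$ in $L^2$. Constants in the pressure do not contribute to $\mathbf F$. Up to an error $O(\nu^M)$, we may therefore replace $\mathbb P$ by
\[
\mathbb P_b=b\otimes b-\tfrac12|b|^2I-2\nu\nabla b.
\]
This tensor is divergence free too. Since $b$ has the same flux as $u^a$,
\[
b=e_1-\frac{\e|\Gamma|}{4\pi}\frac{x}{|x|^3}+O(|x|^{-3}),
\]
and consequently
\[
\mathbf F=-\lim_{R\to\infty}\int_{|x|=R}\mathbb P_b\frac x{|x|}+O(\nu^M)=\e|\Gamma|e_1+O(\nu^M).
\]
This completes the proof of Theorem \ref{t:main}. \qed

\begin{Remark}
The correctors and the estimates of Section \ref{s:outer} need only that $\nu/\e^2$ be bounded by a positive power of $\nu$. The stronger condition on $\mu/\e=\nu/\e^3$ enters in \eqref{psibound} and \eqref{loop}. This quantity is of the order of the crossflow Reynolds number of the layer, and also of the square of its G\"ortler number. Both are associated with stationary instabilities \cite{SG}, which suggests that $1/3$ is a natural limit for the present method. We do not prove that it is optimal. The theorem makes no claim about the uniqueness or dynamical stability of the solutions. It leaves open the impermeable case $\e=0$, and the case of bodies with several rear points, where the single identity \eqref{flux} cannot exclude all Burgers vortices.
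\end{Remark}

\end{document}
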